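\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{externaltheorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{On the Speed of Normality of Numbers\\ with Prescribed Digits in Another Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

How much does the expansion of a real number in one base limit the speed at which it can be normal in another? If speed is ignored, the answer is classical. Multiplicatively dependent bases have the same normal numbers \cite{Max}. On the other hand, Cassels \cite{Cas} and Schmidt \cite{Sch} found numbers that omit a digit in base $s$ and are normal to every base multiplicatively independent of $s$. Becher and Slaman \cite{BS} asked whether the discrepancy functions of independent bases are independent too. They showed that one of them can tend to zero arbitrarily slowly while the others obey a fixed computable bound.

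The theorem of Cassels and Schmidt now extends to ergodic measures of positive entropy \cite{Host,HS} and to certain Cantor sets of dimension zero \cite{BL,BBL}. These results concern randomly chosen points, for which one cannot expect a discrepancy below $N^{-1/2}$. Even with no restriction on the digits, the best bound in the literature for all bases at once is $O(N^{-1/2})$, due to Aistleitner, Becher, Scheerer and Slaman \cite{ABSS}, who describe this order as a barrier for probabilistic constructions. In a single base Levin \cite{Lev} obtained $O((\log N)^2/N)$. No sequence has discrepancy less than $1/N$.

We show that the independence of the bases persists at the best possible exponent. By Theorem~\ref{T1}, every Cantor set of missing digits in base $s$ has a subset of full dimension whose elements have discrepancy $N^{-1+o(1)}$ in every base independent of $s$. Theorem~\ref{T2} says that the same speed is compatible with any expansion whatsoever in base $s$, up to a set of positions of density zero. It also determines how sparse this set can be: changing $N^{1-o(1)}$ of the first $N$ digits is both sufficient and necessary. Theorem~\ref{T3} treats dependent bases and gives the sharp quantitative form of Maxfield's theorem at this speed. For example, discrepancy $N^{-1+o(1)}$ in base $2$ implies discrepancy $O((\log N)^{-1/2})$ in base $4$, and nothing better. Together the three theorems determine, for every pair of bases, what the optimal exponent in the first implies for the order of the discrepancy in the second.

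Theorems~\ref{T1} and~\ref{T2} come from one construction. We choose the digits in base $s$ at random, a window at a time, with a slight bias that pushes every accumulated error in the other bases toward zero. Feedback of this kind is familiar from online discrepancy \cite{Spe,DFGR,BJSS}. The difficulty is that we may use only a singular measure, whose Fourier transform does not decay. Some points $\{r^n\xi\}$ may then be decided by digits chosen long before, and the bias could crowd them into a short interval. Two lemmas deal with this. Lemma~\ref{count}, which rests on Evertse's theorem on sums of $S$-units, shows that few points are affected in this way at any one time. Lemma~\ref{spread} shows that no small bias can concentrate them.

The terms $o(1)$ in our results are not effective, and we prescribe the digits in only one base. We do not address Korobov's question of whether the order $(\log N)/N$ can be attained.

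\section{Theorems}

\begin{notation}
A \emph{base} is an integer at least $2$. Two bases are \emph{dependent} if they have a common power with positive integer exponents, and \emph{independent} otherwise. We write $\{y\}$ for the fractional part of $y$ and $e(y)$ for $e^{2\pi iy}$. The length of an interval $I$ is $|I|$.
\end{notation}

\begin{definition}
For a real $\xi$, a base $r$ and a finite set $J$ of nonnegative integers, let
\[
\Delta(\xi,r,J)=\sup_{0\le u<v\le1}\bigl|\#\{n\in J: u\le\{r^n\xi\}<v\}-(v-u)\#J\bigr|.
\]
The \emph{discrepancy} of $\xi$ in base $r$ is $D_N(\xi,r)=\Delta(\xi,r,\{0,\dots,N-1\})/N$. We call $\xi$ \emph{rapidly normal to base $r$} if $D_N(\xi,r)\le N^{-1+o(1)}$ as $N\to\infty$.
\end{definition}

\begin{theorem}\label{T1}
Let $s$ be a base and $A$ a set of at least two digits in base $s$. The numbers in $[0,1]$ that have all their base $s$ digits in $A$ and are rapidly normal to every base independent of $s$ form a set of Hausdorff dimension $\log\#A/\log s$.
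\end{theorem}

\begin{theorem}\label{T2}
Let $s$ be a base and let $c$ be a nondecreasing integer function with $1\le c(N)\le N$. Say that $\xi$ is $c$-close to $\zeta$ if, for all large $N$, their expansions in base $s$ differ in at most $c(N)$ of the first $N$ digits.
\begin{enumerate}
\item[(1)] If $c(N)=N^{1-o(1)}$, then for every $\zeta\in[0,1)$ some number $c$-close to $\zeta$ is rapidly normal to every base independent of $s$.
\item[(2)] Otherwise, for almost every $\zeta\in[0,1)$, no number $c$-close to $\zeta$ is rapidly normal to any base.
\end{enumerate}
\end{theorem}

\begin{remark}
Changes of density zero preserve the frequencies of all blocks. So any system of block frequencies that occurs in base $s$ occurs for a number rapidly normal to every base independent of $s$. For instance, all digits of such a number outside a set of density zero can equal $0$.
\end{remark}

If $r$ is an integer power of $s$, then rapid normality to $r$ implies rapid normality to $s$, by \eqref{power} below. The next theorem covers the other dependent pairs.

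\begin{theorem}\label{T3}
\begin{enumerate}
\item[(1)] Let $r$ and $s$ be dependent bases. There is a constant $C$ such that for all $\xi$ and $N$, with $N'=\lceil N\log s/\log r\rceil$,
\[
D_N(\xi,s)\le C\Bigl(\log\frac{2}{D_{N'}(\xi,r)}\Bigr)^{-1/2}.
\]
\item[(2)] Let $s$ be a perfect power. There are a real $\xi$ and $c>0$ such that $D_N(\xi,s)\ge c(\log N)^{-1/2}$ for all large $N$, while $D_N(\xi,r)=O_r((\log N)^7/N)$ for every base $r$ that is dependent on $s$ and is not an integer power of $s$.
\end{enumerate}
\end{theorem}

Part (1) is a standard mean square argument made quantitative. Our contribution is part (2). Theorem~\ref{T1} and the first part of Theorem~\ref{T2} will follow from a statement about product measures.

\begin{theorem}\label{T4}
Let $\PP$ be the law of independent digits $x_1,x_2,\dots$ in base $s$, where $x_j$ ranges over a set $A_j$ with $\#A_j\ge2$. Suppose that the differences of elements of $A_j$ have the same greatest common divisor $\delta$ for all $j$, and that $\min_{d\in A_j}\PP(x_j=d)=j^{-o(1)}$. Then there is a probability measure $\nu$ on $\prod_jA_j$ with the following properties.
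\begin{enumerate}
\item[(1)] For $\nu$-almost every sequence, $\xi=\sum_jx_js^{-j}$ is rapidly normal to every base independent of~$s$.
\item[(2)] $\nu(x_j=d)\le2\PP(x_j=d)$ for all $j$ and $d$.
\item[(3)] $\nu(x_1\dots x_N=w)\le e^{o(N)}\PP(x_1\dots x_N=w)$, uniformly in $w$.
\end{enumerate}
\end{theorem}

\section{Lemmas}

\subsection{On the Digits of Frequencies}

Fix a base $s$ and a positive integer $\delta$. As in \cite{Cas,Sch}, Fourier coefficients will be estimated by counting digits of the frequency.

\begin{definition}
For integers $\omega$ and $j$, write $\delta\omega s^{-j}=z_j(\omega)+\theta_j(\omega)$ with $z_j(\omega)\in\Z$ and $\theta_j(\omega)\in[-1/2,1/2)$. We call $j$ a \emph{place} of $\omega$ if $z_{j-1}(\omega)\ne sz_j(\omega)$.
\end{definition}

The integer $z_{j-1}-sz_j=s\theta_j-\theta_{j-1}$ has absolute value at most $s$. Thus the places mark the nonzero digits in a signed expansion of $\delta\omega$.

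\begin{lemma}\label{places}
Let $l$ be a positive integer.
\begin{enumerate}
\item[(i)] If $j$ is a place of $\omega$, then $|\theta_j(\omega)|\ge1/(2s)$. If $\omega$ has no place in $(j-l,j]$, then $|\theta_j(\omega)|\le s^{-l}/2$.
\item[(ii)] If $c_i$ are integers with $\sum|c_i|<s^l$ and $j$ is a place of $\sum c_i\omega_i$, then some $\omega_i$ has a place in $[j-l,j]$.
\item[(iii)] If $\omega\ne0$, its largest place lies in $(\log_s|\omega|,\ \log_s(2\delta|\omega|)+1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integer $j$ is not a place exactly when $\theta_{j-1}=s\theta_j$, and this holds if $|\theta_j|<1/(2s)$. That gives (i), and (ii) follows from (i). For (iii), the largest place is one more than the largest $j$ with $z_j\ne0$.
\end{proof}

Call a finite set $\Pi$ of integers \emph{$(u,v)$-regular} if it has subsets $E$ and $E'$ such that distinct points of $E$ are more than $v$ apart, $\#E'\le\#E/100$, and every point of $\Pi$ is within $u$ of $E\cup E'$. The next lemma cuts a linear relation down to a single cluster of digits.

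\begin{lemma}\label{cluster}
Let $1\le u\le v/100$ and $a\in\Z$. Let $\sum c_i\omega_i=0$ be a relation among integers with at most three terms and with $\sum|c_i|<s^{v/20}$. Let $\Pi_i$ consist of $a$ and the places of $\omega_i$ greater than $a$. Suppose that every $\Pi_i$ is $(u,v)$-regular and that some $\omega_i$ has a place greater than $a+v$. Then
\[
\sum c_i\alpha_is^{j_i}=0
\]
for some integers $j_i\ge0$ and $\alpha_i$, where $|\alpha_i|\le s^{2u+2}$ and the $\alpha_i$ are not all zero.
\end{lemma}

\begin{proof}
Let $E_i,E_i'$ witness regularity, numbered so that $E_1$ is the largest of the $E_i$. Some $\Pi_i$ has diameter greater than $2u$, so $\#E_1\ge2$. Hence $\{a\}\cup\bigcup E'_i$ has fewer than $\#E_1$ points. Each of them is within $v/2$ of at most one point of $E_1$, so some $p\in E_1$ is more than $v/2$ away from all of them. The interval $J=[p-v/2+u,\,p+v/2-u]$ lies to the right of $a$. For each $i$, the places of $\omega_i$ in $J$ lie in one interval of length $2u$.

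On each side of $p$, the interval $J$ therefore contains an interval of length $v/10$ with no place of any $\omega_i$. Choose integers $j_-<p<j_+$ in $J$ such that there is no place in $(j_\pm-\lceil v/20\rceil,j_\pm]$. By Lemma~\ref{places}(i), the integers $\sum c_iz_{j_\pm}(\omega_i)=-\sum c_i\theta_{j_\pm}(\omega_i)$ vanish. So $\sum c_i\beta_i=0$, where
\[
\beta_i=z_{j_-}(\omega_i)-s^{j_+-j_-}z_{j_+}(\omega_i)
=\sum_{j_-<j\le j_+}\bigl(z_{j-1}(\omega_i)-sz_j(\omega_i)\bigr)s^{j-1-j_-}.
\]
The last sum has the required form $\alpha_is^{j_i}$. If $\beta_1=0$, then $\theta_{j_-}(\omega_1)=s^{j_+-j_-}\theta_{j_+}(\omega_1)$, and so $\theta_j(\omega_1)=s^{j_+-j}\theta_{j_+}(\omega_1)$ for all $j$ in between. This is impossible because $p$ is a place of $\omega_1$.
\end{proof}

For a rational $p/q$ in lowest terms let $\Ht(p/q)=\max(|p|,|q|)$. The following is \cite[Corollary 1]{Eve} with exponent $1/2$, applied after removing the common factor of the terms.

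\begin{externaltheorem}[Evertse]\label{evertse}
For a finite set $S$ of primes and an integer $n\ge2$ there is a constant $C$ with the following property. Let $y_1+\dots+y_n=0$ in integers, with no vanishing proper nonempty subsum. If $y_i=a_iu_i$ with integers $a_i,u_i$, and all prime factors of the $u_i$ are in $S$, then $\Ht(y_i/y_j)\le C|a_1\cdots a_n|^2$ for all $i,j$.
\end{externaltheorem}

\begin{definition}
Let $n_r(t)=\lfloor t/\log_sr\rfloor$. Given bases $r,r'$ and integers $t>a\ge0$, we call $t$ \emph{$(l,M)$-resonant at $a$} if there are integers $h,h'$, not both zero and of absolute value at most $s^l$, such that $hr^{n_r(t)}+h'r'^{\,n_{r'}(t)}$ has at most $M$ places greater than $a$.
\end{definition}

\begin{lemma}\label{count}
Let $r,r',s$ be pairwise independent and $\gamma>0$. There is a constant $C$ such that, for all $a\ge0$ and $l,M,\Lambda\ge2$, at most $ClM^C\Lambda^\gamma$ integers in $(a,a+\Lambda]$ are $(l,M)$-resonant at $a$.
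\end{lemma}

\begin{proof}
By a dyadic decomposition it suffices to count the resonant $t$ in $(a+\Lambda/2,a+\Lambda]$. For each of them fix witnesses $h_t,h'_t$, with corresponding frequency $\omega_t$. By splitting into three cases and using symmetry, we may assume either that $h'_t=0$ for all $t$ or that $h_th'_t\ne0$ for all $t$. Let $\Pi_t$ consist of $a$ and the places of $\omega_t$ greater than $a$.

Let $B$ be a large integer. Implied constants in this proof do not depend on $B$. A \emph{scale} is a power $w$ of $B$ with $B^2l\le w\le\Lambda/B^2$. Call $t$ \emph{regular at $w$} if $\Pi_t$ is $(w/B^2,Bw)$-regular.

Let $P_t(u)$ be the largest size of a subset of $\Pi_t$ whose points are more than $u$ apart. If $P_t(w/B^2)\le1.01P_t(Bw)$, then $t$ is regular at $w$: take $E$ of size $P_t(Bw)$ and extend it to a maximal $(w/B^2)$-separated set. The function $P_t$ is monotone with values in $[1,M+1]$, so the product of $P_t(w/B^2)/P_t(Bw)$ over all scales is at most $(M+1)^3$. Hence each $t$ is regular at all but $O(\log M)$ scales.

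\medskip\noindent\emph{Claim. There is a $q$, independent of $B$, such that for large $B$ no interval of length $w$ contains $q$ of our integers that are regular at $w$ and pairwise at least $w/B$ apart.}
\medskip

Suppose there are $q$ such integers, the least being $t_0$. For each of them write
\[
\omega_t=G_tU+G'_tU',\qquad U=r^{n_r(t_0)},\qquad G_t=h_tr^{n_r(t)-n_r(t_0)},
\]
with $U',G'_t$ defined likewise from $r'$. Then $|G_t|,|G'_t|\le s^{2w}$ and $U\ge s^{a+\Lambda/2}/r$. By independence there is a linear combination $\varphi$ of the valuations at the primes dividing $rr's$ such that $\varphi(s)=0$ and $\varphi(r)\varphi(r')\ne0$. It satisfies $\varphi(y)=O(\log\Ht(y))$.

Suppose first that all $h'_t$ vanish. Take two of the integers, $t_1$ and $t_2$, and index by $1$ and $2$. By Lemma~\ref{places}(iii), $\omega_1$ has a place greater than $a+Bw$. Lemma~\ref{cluster}, applied to $G_2\omega_1-G_1\omega_2=0$, gives $G_2\alpha_1s^{j_1}=G_1\alpha_2s^{j_2}\ne0$. Applying $\varphi$ gives $t_1-t_2=O(w/B^2)$, a contradiction for large $B$.

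Now suppose that no $h_th'_t$ vanishes. Put $\lambda=\varphi(r)/\log_sr$ and $\lambda'=\varphi(r')/\log_sr'$. Consider the linear forms $t_i-t_j$, for $i\ne j$ in $\{1,2,3\}$, and
\begin{equation}\label{forms}
\lambda(t_{\pi(1)}-t_{\pi'(1)})+\lambda'(t_{\pi(2)}-t_{\pi'(2)}),
\end{equation}
for permutations $\pi,\pi'$ with $\pi(3)\ne\pi'(3)$. The form \eqref{forms} is nonzero, since the coefficient of $t_{\pi(3)}$ is $-\lambda$ or $-\lambda'$. So there is a constant $c>0$ such that each form has absolute value less than $cw/B$ on at most $q^2$ of the $q^3$ triples of our integers. If $q$ exceeds the number of forms, we can fix a triple on which every form has absolute value at least $cw/B$.

Let $(c_1,c_2,c_3)$ be the cross product of $(G_1,G_2,G_3)$ and $(G'_1,G'_2,G'_3)$. Then $\sum c_i\omega_i=0$ and $\sum|c_i|\le6s^{4w}$. The independence of $r$ and $r'$ gives
\begin{equation}\label{indep}
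|b|=O\bigl(\log\Ht(r^br'^{\,b'})\bigr)\qquad(b,b'\in\Z).
\end{equation}
Thus $c_3\ne0$, since otherwise $t_1-t_2=O(l)=O(w/B^2)$. From $c_3U=G'_2\omega_1-G'_1\omega_2$ we see that $|\omega_1|$ or $|\omega_2|$ exceeds $s^{a+Bw}$. Lemma~\ref{cluster} now gives
\[
\sum_\pi\sgn(\pi)\,G_{\pi(1)}G'_{\pi(2)}\alpha_{\pi(3)}s^{j_{\pi(3)}}=0,
\]
where some terms are nonzero. Take two terms $\pi\ne\pi'$ in a minimal vanishing subsum of the nonzero terms. By Theorem~\ref{evertse},
\[
\log\Ht(r^br'^{\,b'}s^{b''})=O(w/B^2),
\]
where $b=n_r(t_{\pi(1)})-n_r(t_{\pi'(1)})$, $b'=n_{r'}(t_{\pi(2)})-n_{r'}(t_{\pi'(2)})$ and $b''=j_{\pi(3)}-j_{\pi'(3)}$. If $\pi(3)=\pi'(3)$, then $b''=0$ and $\pi(1)\ne\pi'(1)$, which contradicts \eqref{indep}. Otherwise, applying $\varphi$ shows that \eqref{forms} is $O(w/B^2)$, again a contradiction. This proves the claim.

Group the integers $t$ by the set of scales at which they are regular. There are at most $2^{\log_B\Lambda}$ groups. A given group meets at most $2q$ of the $B$ equal parts of a $B$-adic interval of length $w$, except at $O(\log M)$ scales. Descending through the scales, we find at most
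\[
B^6\,l\,B^{O(\log M)}(4q)^{\log_B\Lambda}
\]
integers in all. This also holds if there is no scale. It remains to choose $B$ with $\log_B(4q)\le\gamma$.
\end{proof}

\subsection{On Discrepancy}

Let $r\ge3$ and $N\ge r^2$, and put $L=\lceil\log_rN\rceil$. Let $\chi_1,\dots,\chi_{r-1}$ be an orthonormal basis for the real functions of mean zero on the digits in base $r$, with the uniform measure. Write $y_1y_2\dots$ for the digits of $y\in[0,1)$. Let $\T_r$ consist of the functions
\[
\chi_a(y_1)\qquad\text{and}\qquad\chi_a(y_1)\,\mathbf 1[y_2\dots y_{l-1}=v]\,\chi_b(y_l),
\]
where $2\le l\le L$ and $v$ is a word of length $l-2$. For $f\in\T_r$ let $\mu_f=\int_0^1f^2$, so that $1/N\le\mu_f\le1$.

With constants depending on $r$, there are $O(N)$ such functions, and $O(\log N)$ of them are nonzero at any point. Each is bounded by $O(1)$, has $O(1)$ jumps, and is supported on $O(1)$ intervals of total length $\mu_f$.

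\begin{lemma}\label{tests}
The functions $y\mapsto f(\{r^ny\})$, for $f\in\T_r$ and $n\ge0$, have mean zero and are orthogonal. If $J$ is an interval of $O(N)$ integers and $|\sum_{n\in J}f(\{r^n\xi\})|\le Y$ for all $f\in\T_r$, then $\Delta(\xi,r,J)=O((Y+1)\log N)$.
\end{lemma}

\begin{proof}
If two of the functions involve different intervals of digits, integrate first over an extreme digit that occurs in only one of them. If they involve the same interval, orthogonality is immediate.

Let $e_l$ be the largest error in the number of occurrences of a word of length $l$ at the positions given by $J$. Then $e_0=0$ and $e_1=O(Y)$. For digits $d,d'$ we have, with the evident positions,
\[
\mathbf 1_{dvd'}=(\mathbf 1_d-\tfrac1r)\mathbf 1_v(\mathbf 1_{d'}-\tfrac1r)+\tfrac1r\mathbf 1_{dv}+\tfrac1r\mathbf 1_{vd'}-\tfrac1{r^2}\mathbf 1_v .
\]
Hence $e_l\le O(Y+1)+\frac23e_{l-1}+\frac19e_{l-2}$, and $e_l=O(Y+1)$ for $l\le L$. Any interval is a union of $O(L)$ $r$-adic intervals of length at least $r^{-L}$ and parts of two intervals of length $r^{-L}\le1/N$.
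\end{proof}

The next lemma is the rounding argument of Beck and Fiala \cite{BF}. It is used only for Theorem~\ref{T3}.

\begin{lemma}\label{round}
Let $v_1,\dots,v_n$ be random vectors in $\mathbb R^d$, each with finitely many values, all of $\ell^1$ norm at most $t$. One can choose a value $u_i$ of each $v_i$ so that $\|\sum u_i-\sum\E v_i\|_\infty\le2t$.
\end{lemma}

\begin{proof}
Give each value of each $v_i$ its probability as a weight. Suppose that $n'>0$ weights lie strictly between $0$ and $1$. They belong to at most $n'/2$ indices $i$. Call a coordinate heavy if the absolute values of that coordinate in the $n'$ corresponding vectors add up to more than $2t$. Fewer than $n'/2$ coordinates are heavy. So we can move these weights, keeping the total weight of each $i$ and the heavy coordinates of the weighted sum, until one more weight reaches $0$ or $1$. Repeat. After a coordinate ceases to be heavy, it changes by at most $2t$ in all.
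\end{proof}

\subsection{On Perturbed Product Measures}\label{setting}

\begin{notation}
From here to the end of Section~\ref{tools}, fix $\PP$ as in Theorem~\ref{T4}. Fix also a finite set $R$ of at least two bases, each at least $3$, which are independent of each other and of $s$. The integer $N$ is large in terms of these data, and constants may depend on them. A quantity is \emph{negligible} if it is $O(N^{-C})$ for every $C$. Let $\rho=N^{-o(1)}$ be the least value of $\PP(x_j=d)$ for $j\le2N$ and $d\in A_j$. Put
\[
k=\lceil(\log N)^2\rceil,\quad H=N^{10},\quad m=\lceil k/\rho\rceil,\quad m'=k^3m,\quad M=k^3m',\quad\eta=\frac1{km'} .
\]
Thus $M=N^{o(1)}$, and $e^{-ck}$ is negligible for each $c>0$. Let $\xi_j=\sum_{i\le j}x_is^{-i}$, and let $\F_j$ be the $\sigma$-algebra generated by $x_1,\dots,x_j$.
\end{notation}

\begin{lemma}\label{decay}
If $0\le a<b\le2N$ and $\omega$ has at least $m$ places in $(a,b]$, then $\E_\PP\,e(\omega(\xi_b-\xi_a))$ is negligible.
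\end{lemma}

\begin{proof}
The integer $\delta$ is a combination, with bounded integer coefficients, of differences of elements of $A_j$. So at a place $j$ there is such a difference $d$ for which $d\omega s^{-j}$ is at distance at least $c>0$ from the integers. Then $|\E_\PP\,e(\omega x_js^{-j})|\le1-c'\rho$. Multiply over $j$.
\end{proof}

\begin{definition}
A \emph{term} is a pair $(r,n)$ with $r\in R$ whose \emph{time} $t=n\log_sr$ lies in $(N,2N-k]$. Its \emph{point} is $y(r,n)=\{r^n\xi_{\lfloor t\rfloor+k}\}$. The term is \emph{open at} an integer $a\in[N,t)$ if, for some integer $h\in[1,H]$, the frequency $hr^n$ has at most $M$ places greater than $a$.
\end{definition}

A term open at $a$ is open at every integer in $[a,t)$. Since $r^n$ is $r^{n_r(\lfloor t\rfloor)}$ times an integer at most $rs$, Lemma~\ref{count} with $l=k$ and arbitrarily small $\gamma$ shows that
\begin{equation}\label{open}
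\text{at most $K=N^{o(1)}$ terms are open at any one integer.}
\end{equation}
For $h\le H$, all places of $hr^n$ are at most $\lfloor t\rfloor+k$. So if a term with point $y$ is not open at $a\in[N,t)$, then Lemma~\ref{decay} and the Erd\H os--Tur\'an inequality \cite{KN} give, for every arc $I$,
\begin{equation}\label{uniform}
\PP(y\in I\mid\F_a)=|I|+O(1/H).
\end{equation}

Fix $x_1,\dots,x_N$ and divide $(N,2N]$ into consecutive \emph{windows} of length at least $k$. A law $\nu$ for $x_{N+1},\dots,x_{2N}$ is \emph{admissible} if the digits in each window, given all earlier digits, have density between $1-\eta$ and $1+\eta$ with respect to $\PP$. Over many windows such a law can be far from $\PP$. Nevertheless the upper bound in \eqref{uniform} survives, up to a factor of two.

\begin{lemma}\label{spread}
For every term that is not open at $N$, with time $t$ and point $y$, there is an integer $b\in[N,\lfloor t\rfloor+k)$ such that the term is open at every integer in $[b,t)$ and
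\[
\nu(y\in I\mid\F_b)\le2|I|+3/H
\]
for every admissible $\nu$ and every arc $I$.
\end{lemma}

\begin{proof}
Let the term be $(r,n)$. Put $q_0=1$ and $b_0=\lfloor t\rfloor+k$. Given $q_i\le H$ and $b_i$, let $b_{i+1}\ge N$ be the largest integer such that $q_ir^n$ has $m'$ places in $(b_{i+1},b_i]$. We check its existence below. Let $\mathcal U_i$ be the set of multiples $h\in[1,H]$ of $q_i$ for which $hr^n$ has fewer than $m$ places in $(b_{i+1},b_i]$. If $\mathcal U_i$ is empty, stop and put $b=b_{i+1}$. Otherwise let $q_{i+1}=\gcd\mathcal U_i$.

This greatest common divisor is a combination of at most $1+\log_2H\le k$ elements of $\mathcal U_i$. After reducing all but the first coefficient modulo the first element, the absolute values of the coefficients add up to less than $s^k$. By Lemma~\ref{places}(ii), $q_{i+1}r^n$ has at most $(k+1)km+k<m'$ places in $(b_{i+1},b_i]$. So $q_{i+1}$ is a proper multiple of $q_i$, and there are $O(\log N)$ steps.

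By the same lemma, $q_ir^n$ has at most $(k+1)m'+k$ places in each earlier interval $(b_{j+1},b_j]$. It has none beyond $b_0$. If it had fewer than $m'$ places in $(N,b_i]$, it would have at most $M$ places greater than $N$, contrary to hypothesis. So $b_{i+1}$ exists. The same count at the last step shows that the term is open at every integer in $[b,t)$.

Let $\psi_0\ge\mathbf 1_I$ be Selberg's trigonometric polynomial, of degree at most $H$ and mean $|I|+1/(H+1)$ \cite[Chapter 1]{Mon}. Define $\psi_{i+1}$ by averaging the function
\[
\tilde\psi_i(u)=\E_\PP\,\psi_i\bigl(u+r^n(\xi_{b_i}-\xi_{b_{i+1}})\bigr)
\]
over the translations by multiples of $1/q_{i+1}$, or over all translations at the last step. Each $\psi_i$ is nonnegative, has degree at most $H$ and has the mean of $\psi_0$. The last one is constant, and each of the others has its frequencies in $q_i\Z$. The averaging removes only frequencies outside $\pm\mathcal U_i$. By Lemma~\ref{decay}, $\psi_{i+1}-\tilde\psi_i$ is negligible.

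Let $J$ be the set of $j\in(b_{i+1},b_i]$ such that $j\le b_{i+1}+k$ or $q_ir^n$ has a place in $(j-k,j]$. For any other $j$ in $(b_{i+1},b_i]$, changing $x_j$ within $A_j$ moves $q_ir^n\xi_{b_i}$ by at most $s^{1-k}$ modulo $1$. So, given $\F_{b_{i+1}}$, the value $\psi_i(r^n\xi_{b_i})$ depends only on the digits in $J$, up to a negligible error.

The set $J$ meets at most $2m'+2$ windows. By successive conditioning, the joint law of its digits under $\nu(\cdot\mid\F_{b_{i+1}})$ is at most $\kappa$ times their law under $\PP$, where
\[
\kappa=\Bigl(\frac{1+\eta}{1-\eta}\Bigr)^{2m'+2}=e^{O(1/k)}.
\]
Hence, up to a negligible error,
\[
\E_\nu\bigl[\psi_i(r^n\xi_{b_i})\mid\F_{b_{i+1}}\bigr]\le\kappa\,\psi_{i+1}(r^n\xi_{b_{i+1}}).
\]
Iterate this inequality. The product of the $O(\log N)$ factors $\kappa$ is at most $2$.
\end{proof}

\subsection{On Steering}

Fix $\epsilon\in(0,1/100)$, let $N$ be large also in terms of $\epsilon$, and put
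\[
W_1=\lceil N^\epsilon\rceil,\qquad W_2=W_1^2,\qquad W=W_1^{10}.
\]
Consider a window $(a,a+W]\subseteq(N,2N]$. A term is \emph{good} for this window if its time lies in $(a,a+W-k]$ and it is not open at $a$. For $f\in\T_r$, let $X_f$ be the sum of $f(y(r,n))$ over the good terms with base $r$. We regard the families $\T_r$ as disjoint, with union $\T$. The next lemma says that one small bias can push all the sums $X_f$ in prescribed directions.

\begin{lemma}\label{steer}
Fix $x_1,\dots,x_a$ and signs $\sigma_f\in\{-1,1\}$ for $f\in\T$. There are a number $V\ge W_1^4$ and a function $Z$ of the digits in the window such that $|Z|\le1$, $\E_\PP Z=0$ and
\[
\E_\PP\bigl[(1-\eta Z)X_f\bigr]=-(\sigma_f+o(1))\,\mu_fV\qquad(f\in\T).
\]
The error is uniform in $f$, the signs, the window and the earlier digits.
\end{lemma}

\begin{proof}
All expectations are under $\PP$, given $\F_a$. Divide the window into intervals $(a_i,a_i+W_1]$. In as many of them as possible, choose an integer $t_i\in(a_i+k,a_i+W_1-k]$ such that
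\begin{enumerate}
\item[(A)] no term $(r,n_r(t_i))$ with $r\in R$ is open at $a_i$;
\item[(B)] $t_i-W_2$ exceeds $a$ and is not $(3W_2,M)$-resonant at $a$ for any two distinct bases in $R$.
\end{enumerate}
By \eqref{open}, condition (A) excludes $N^{o(1)}$ integers in each interval. By Lemma~\ref{count}, condition (B) excludes $W_2N^{o(1)}$ integers altogether. So the number $T$ of chosen integers is at least $W/(2W_1)$. The terms in (A) are good. Put
\[
g_i=\sum_{r\in R}\ \sum_{f\in\T_r}\sigma_f\,f\bigl(y(r,n_r(t_i))\bigr).
\]
Then $g_i$ is $\F_{a_i+W_1}$-measurable, $|g_i|\le k/2$, and $\E[g_i\mid\F_{a_i}]=O(N^{-9})$ by \eqref{uniform}. By Azuma's inequality, each fixed set $\mathcal I$ of indices satisfies
\begin{equation}\label{azuma}
\Bigl|\sum_{i\in\mathcal I}g_i\Bigr|\le\tfrac12k^2\sqrt{\#\mathcal I}
\end{equation}
outside an event of negligible probability. We shall prove that
\begin{equation}\label{corr}
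\E\Bigl[X_f\sum_ig_i\Bigr]=(\sigma_f+o(1))\,\mu_fT.
\end{equation}
This suffices. Indeed, let $Z_0=\sum g_i/(k^2\sqrt T)$, and obtain $Z$ by truncating $Z_0$ to $[-1/2,1/2]$ and subtracting the mean. Then $\E|Z-Z_0|=O(N^{-8})$. Also $X_f=O(W)$, $\E X_f=O(W/H)$ and $\mu_f\ge1/N$. The lemma follows with $V=\eta\sqrt T/k^2$.

To prove \eqref{corr}, fix $f\in\T_r$ and a good term $(r,n)$, with time $t$ and point $y$. We estimate $\E[f(y)g_i]$ in three ranges.

\emph{The range $|t-t_i|\le W_2$.} Let $r'\in R$, $n'=n_{r'}(t_i)$ and $y'=y(r',n')$. For $|h|,|h'|\le H$ put $\omega=hr^n+h'r'^{\,n'}$. Up to a negligible error, $hy+h'y'$ equals $\omega\xi_{a+W}$ modulo $1$. The frequency $\omega$ is an integer combination of $r^{n_r(t_i-W_2)}$ and $r'^{\,n_{r'}(t_i-W_2)}$, with coefficients whose absolute values add up to at most $s^{3W_2}$. By (B), it has more than $M$ places in $(a,a+W]$, unless $h=h'=0$, or $r=r'$ and $\omega=0$.

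By Lemma~\ref{decay}, these Fourier coefficients of $(y,y')$ therefore differ negligibly from those of $(\{r^nu\},\{r'^{\,n'}u'\})$. Here $u,u'$ are uniform on $[0,1)$, independent if $r\ne r'$ and equal if $r=r'$. Let $f'\in\T_{r'}$, and replace $f,f'$ by their Fej\'er means of degree $H$. This changes their values by $O(H^{-1/2})$ except within $H^{-1/2}$ of a jump. By \eqref{uniform}, the expectation of their product changes by $O(H^{-1/2})$ for either pair. Lemma~\ref{tests} now shows that $\E[f(y)f'(y')]$ is $O(N^{-5})$, with an additional $\mu_f$ when $(r,n,f)=(r',n',f')$. Summing over $f'$,
\[
\E[f(y)g_i]=\sigma_f\mu_f\,\mathbf 1[n=n_r(t_i)]+O(N^{-4}).
\]

\emph{The range $t<t_i-W_2$.} Here $y$ is $\F_{a_i}$-measurable, so $\E[f(y)g_i]=O(N^{-9})$.

\emph{The range $t>t_i+W_2$.} If the term is not open at $a_i+W_1$, then $\E[f(y)g_i]=O(k/H)$ by \eqref{uniform}. Otherwise call $i$ exceptional for the term. For a term with exceptional indices, let $i$ be the first and put $d=t-a_i-W_1\ge W_2/2$. The term has at most $2d/W_1$ exceptional indices. Since $\E|f(y)|=O(\mu_f)$, their total contribution is $O(\mu_fk^2\sqrt{d/W_1})$ by \eqref{azuma}.

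Such a term is open at every integer in $[t-d,t)$. If $d\in[2^j,2^{j+1})$, one of these integers is a multiple of $2^j$. So by \eqref{open} there are $O(KW2^{-j})$ terms with $d$ in this range. The exceptional indices of all the terms contribute
\[
O\Bigl(\mu_fKk^2W\sum_{2^j\ge W_2/4}(2^jW_1)^{-1/2}\Bigr)=O\bigl(\mu_fTKk^2W_1^{-1/2}\bigr)=o(\mu_fT).
\]
The other errors add up to $O(W^2N^{-4})=o(\mu_f)$. This proves \eqref{corr}.
\end{proof}

\section{Proofs of Theorems}

\subsection{Tools}\label{tools}

The following lemma provides one stage of the construction.

\begin{lemma}\label{stage}
For all large $N$ and any $x_1,\dots,x_N$, there is an admissible law $\nu$ for $x_{N+1},\dots,x_{2N}$ under which the following holds with probability at least $1-1/N$. Whatever the later digits of $\xi$ are,
\[
\Delta(\xi,r,J)\le N^{21\epsilon}
\]
for every $r\in R$ and every interval $J$ of integers $n$ with $s^N<r^n\le s^{2N}$.
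\end{lemma}

\begin{proof}
Use the windows $(N+(i-1)W,N+iW]$ for $1\le i<\lfloor N/W\rfloor$. The remaining digits form a last window and follow $\PP$. Discard the $O(W)$ pairs $(r,n)$ whose times are in the last window, and the at most $K$ terms that are open at $N$. Call a remaining term \emph{late} if it is not good for the window containing its time. Each window has at most $K'=K+O(k)=N^{o(1)}$ late terms. For $f\in\T_r$, let $X_f(i)$ and $Y_f(i)$ be the sums of $f(y)$ over the good and the late terms of base $r$ in window $i$.

We cannot steer the late terms. We hold their contribution in a reserve $Q_f$ and release it slowly into the sum $S_f$ that we do steer.

\medskip\noindent\emph{Initial step.} Put $S_f(0)=Q_f(0)=0$ for every $f\in\T$.

\medskip\noindent\emph{Step $i$.} Let $\sigma_f$ be the sign of $S_f(i-1)$, with $\sigma_f=1$ at zero. Choose the digits of window $i$ with the density $1-\eta Z$ of Lemma~\ref{steer}. Let $U_f(i)$ be the point of $[-W_1\mu_f,W_1\mu_f]$ nearest to $Q_f(i-1)$, and put
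\[
S_f(i)=S_f(i-1)+X_f(i)+U_f(i),\qquad Q_f(i)=Q_f(i-1)+Y_f(i)-U_f(i).
\]

Since $Y_f(i-1)$ is known by the end of window $i$, so is $S_f(i)$. Thus the steps define an admissible law $\nu$. Note that $S_f(i)+Q_f(i)=\sum_{j\le i}(X_f(j)+Y_f(j))$. We bound the two summands separately.

\medskip\noindent\emph{The reserve.} To each late term attach the interval $(b,\lfloor t\rfloor+k]$ from Lemma~\ref{spread}. If it contains $j$, then either the term is open at $j-1$ or $|t-j|\le k$. So, enlarging the constant in $K'$ if necessary, no integer lies in more than $K'$ of these intervals. Assigning them greedily in order of their left endpoints, we divide the late terms into $K'$ classes with disjoint intervals in each class.

Within a class, the event $f(y)\ne0$ has probability $O(\mu_f)$ given the points of all earlier terms, by Lemma~\ref{spread}. Among any fixed $n$ terms of the class, the number $\Xi$ of these events that occur satisfies $\E_\nu e^\Xi\le e^{C\mu_fn}$. Hence $\Xi\le C\mu_fn+k$ with probability at least $1-e^{-k}$. Sum over the classes and take a union bound. Outside an event of negligible probability, every $f$ and every interval $\mathcal I$ of windows satisfy
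\[
\sum_{i\in\mathcal I}|Y_f(i)|=O(K'\mu_f\#\mathcal I+K'k)\le W_1(\mu_f\#\mathcal I+1).
\]
Since $|Q_f(i)|\le\max(|Q_f(i-1)|-W_1\mu_f,0)+|Y_f(i)|$, it follows that
\[
|Q_f(i)|\le\max_{j\le i}\Bigl(\sum_{j\le j'\le i}|Y_f(j')|-(i-j)W_1\mu_f\Bigr)\le2W_1 .
\]

\medskip\noindent\emph{The steered sum.} Condition on the digits before window $i$, and write $S=S_f(i-1)$ and $G=X_f(i)+U_f(i)$. We have $G=O(W)$. By \eqref{uniform}, $\E_\nu|G|=O(W\mu_f)$, so $\E_\nu G^2\le CW^2\mu_f$. By Lemma~\ref{steer}, $\sigma_f\E_\nu G\le-\mu_fV/2$. With $\lambda=W^{-2}$, Taylor's formula gives
\begin{align*}
\E_\nu\cosh(\lambda(S+G))&\le\cosh\lambda S+\lambda\sinh(\lambda S)\,\E_\nu G+\lambda^2\cosh(\lambda S)\,\E_\nu G^2\\
&\le\cosh\lambda S+\lambda\mu_f\bigl(C\cosh\lambda S-\tfrac12V|\sinh\lambda S|\bigr)\\
&\le\cosh\lambda S+1,
\end{align*}
because $\cosh u\le1+|\sinh u|$ and $V\ge2C$. Thus, without conditioning, $\E_\nu\cosh(\lambda S_f(i))\le N$. By Markov's inequality, $|S_f(i)|\le kW^2$ for all $f$ and $i$, outside an event of negligible probability.

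\medskip\noindent\emph{Conclusion.} By Lemma~\ref{spread}, with probability $1-O(N^2/H)$ no remaining term $(r,n)$ has its point $y$ within $1/H$ of a multiple of $r^{-\lceil\log_rN\rceil}$. Since $|r^n\xi-r^n\xi_{\lfloor t\rfloor+k}|\le s^{1-k}$, we then have $f(y)=f(\{r^n\xi\})$ for all $f\in\T_r$, whatever the later digits are. Discarded terms and incomplete windows contribute $O(W)$. So $\sum_{n\in J}f(\{r^n\xi\})=O(kW^2)$, and Lemma~\ref{tests} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T4}}

For $u\ge5$, let $R_u$ be the set of bases $g^{u!}$, where $2\le g\le u$ and $g$ is independent of $s$ and is not a perfect power. Let $\epsilon_u=1/(101u)$. Choose an increasing sequence $N_u$ such that Lemma~\ref{stage} holds for $R_u$ and $\epsilon_u$ when $N\ge N_u$, and such that $2\,u!\,u^{u!}\le N_u^{\epsilon_u}$.

\medskip\noindent\emph{Initial stage.} Choose the digits according to $\PP$ up to the first power of $2$ that is at least $N_5$.

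\medskip\noindent\emph{Later stages.} Given the first $N=2^i$ digits, let $u$ be largest with $N_u\le N$. Choose the next $N$ digits by Lemma~\ref{stage}, for $R_u$ and $\epsilon_u$.

\medskip
This defines $\nu$. The conditional density of every window is at most $1+\eta$, where $\eta\le1$ tends to zero from stage to stage. That gives (2) and (3).

By the Borel--Cantelli lemma, almost surely the conclusion of Lemma~\ref{stage} holds at all but finitely many stages. Let $r=g^a$ be independent of $s$, with $g$ not a perfect power. Consider such a stage with $u\ge\max(g,a)$, and an interval $J$ of integers $n$ with $s^N<r^n\le s^{2N}$. Divide $J$ into residue classes modulo $u!/a$. Apart from at most one point, the points $\{r^n\xi\}$ of a class are obtained from consecutive points of the stage in base $g^{u!}$ by multiplication by a fixed integer $h\le u^{u!}$. The preimage of an interval under this multiplication is a union of $h$ intervals. Hence
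\[
\Delta(\xi,r,J)\le u!\,(u^{u!}N^{21\epsilon_u}+1)\le N^{22\epsilon_u}.
\]
Since $\Delta$ is subadditive in $J$ and $\epsilon_u\to0$, summing over the stages gives (1).\qed

\subsection{Proof of Theorem~\ref{T1}}

Apply Theorem~\ref{T4} with every digit uniform on $A$. By (1), the set in question has full measure for the law of $\xi$ under $\nu$. By (3), an interval of length $s^{-N}$ has measure at most $e^{o(N)}(\#A)^{-N}$. The mass distribution principle gives dimension at least $\log\#A/\log s$, which is the dimension of the whole Cantor set.\qed

\subsection{Proof of Theorem~\ref{T2}}

(1) Choose a nonincreasing function $\epsilon(N)\le1/2$, tending to zero, with $c(N)\ge N^{1-\epsilon(N)}$ for large $N$. Put
\[
\rho_j=j^{-\epsilon(\lceil j/2\rceil)}(\log(j+10))^{-5}.
\]
Under $\PP$, let $x_j$ be the $j$th digit of $\zeta$ with probability $1-\rho_j$, and a fixed adjacent digit with probability $\rho_j$. Theorem~\ref{T4} applies with $\delta=1$. Under $\nu$, the expected number of changed digits among the first $2N$ is at most
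\[
2\sum_{j\le2N}\rho_j=O\bigl(N^{1-\epsilon(N)}(\log N)^{-5}\bigr).
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely this number is at most $c(N)$ whenever $N$ is a large power of $2$. As $c$ is nondecreasing, $\xi$ is almost surely $c$-close to $\zeta$. It is also almost surely rapidly normal to every base independent of $s$.

(2) There is a $\beta\in(0,1/3)$ such that $c(N)\le N^{1-3\beta}$ for infinitely many $N$. Fix a base $r$. Let $\Gamma_N$ be the set of numbers in $[0,1)$ such that, for every $n\le n_r(N)$, the number of zeros among the first $n$ digits in base $r$ is within $N^\beta$ of $n/r$. A number rapidly normal to base $r$ belongs to $\Gamma_N$ for all large $N$.

By the central limit theorem, for a suitable $C$ the number of zeros in a block of $\lceil CN^{2\beta}\rceil$ uniform digits deviates from its mean by more than $2N^\beta$ with probability at least $1/2$. So $\Gamma_N$ has Lebesgue measure at most $\exp(-c'N^{1-2\beta})$ for some $c'>0$. It is a union of intervals of length at least $s^{-N}$, so the $s$-adic intervals of length $s^{-N}$ that meet it have at most three times its measure.

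At most $(sN)^{c(N)}$ words of length $N$ are within $c(N)$ changes of a given word. Therefore the set of $\zeta$ whose first $N$ digits are within $c(N)$ changes of those of an element of $\Gamma_N$ has measure at most
\[
3(sN)^{c(N)}\exp(-c'N^{1-2\beta}).
\]
This tends to zero along a sequence of $N$. So the numbers $\zeta$ that belong to these sets for all large $N$ form a null set. Take the union over $r$.\qed

\subsection{Proof of Theorem~\ref{T3}}

Write $s=g^b$, with $g$ not a perfect power. The bases dependent on $s$ are the $r=g^a$. For $0\le j<a$, multiplication by $g^j$ increases discrepancy by a factor of at most $g^j$. Hence, for every $n$,
\begin{equation}\label{power}
D_{an}(\xi,g)\le g^aD_n(\xi,g^a),
\end{equation}
and this holds for any base $g$.

(1) Put $D=D_{N'}(\xi,r)\ge1/N'$. For an interval $I$ let $f=\mathbf 1_I-|I|$ and $F(y)=L^{-1}\sum_{l<L}f(\{s^ly\})$. Since $|\int f(y)f(\{s^ly\})\,dy|\le2s^{-l}$, we have $\int F^2=O(1/L)$. The total variation of $F^2$ is $O(s^L)$. By the Cauchy--Schwarz inequality, Koksma's inequality \cite{KN} and \eqref{power},
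\[
\Bigl|\frac1N\sum_{n<N}f(\{s^n\xi\})\Bigr|\le\frac{2L}N+\Bigl(\frac1N\sum_{j<aN'}F(\{g^j\xi\})^2\Bigr)^{1/2}
\le\frac{2L}N+C\Bigl(\frac1L+s^LD\Bigr)^{1/2}.
\]
With $L=\lceil\log(2/D)/(2\log s)\rceil$, the right side is $O(L^{-1/2})$.

(2) Now $b\ge2$. We construct the digits $x_0,x_1,\dots$ of $\xi$ in base $g$, where $x_p$ is the first digit of $\{g^p\xi\}$. Put $z=e(1/b)$ and $\chi(d)=d-(g-1)/2$. For each $i\ge b$ in turn, stage $i$ adds $2^i$ blocks of length $\ell$, where $k=2i$ and $\ell$ is a prime in $(2k,4k)$. We first describe a random stage and then round it.

\medskip\noindent\emph{The random stage.} The blocks are independent. The block starting at position $p_0$ has density
\[
1+\frac{\re Y}{\max(|Y|,\sqrt k)},\qquad Y=\sum_{p_0\le p<p_0+k}z^p\chi(x_p),
\]
with respect to uniform digits. This is a probability density, because $d\mapsto g-1-d$ changes the sign of $Y$. For uniform digits, $\E(\re Y)^2\ge c_1k$ and $\E|Y|^4=O(k^2)$. So by the Cauchy--Schwarz inequality, the expected sum of $\cos(2\pi p/b)\chi(x_p)$ over a biased block is
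\begin{equation}\label{bias}
\E_{\mathrm{uniform}}\frac{(\re Y)^2}{\max(|Y|,\sqrt k)}\ge c_2\sqrt k .
\end{equation}

Place a word $w$ of length at most $k$ at a position $p$, inside the stage. It meets the first $k$ digits of at most one block. If there is no such block, its probability is $g^{-|w|}$. If that block starts at $p_0$, its probability is $g^{-|w|}+\re(z^{p_0}\gamma)$, where $|\gamma|\le1$ and $\gamma$ depends only on $w$ and $p-p_0$.

Let $a\le i$ with $b\nmid a$, and sum over the multiples $p$ of $a$ in an interval. For each of the $O(k)$ values of $p-p_0$, the starting point $p_0$ runs through a progression of difference $a\ell$, and $z^{a\ell}\ne1$. Hence the expected number of these occurrences of $w$ is within $O(k)$ of its value for uniform digits.

\medskip\noindent\emph{Rounding.} For each dyadic interval $J$ of positions, no longer than the stage, record two kinds of statistics. The first is the sum of $\cos(2\pi p/b)\chi(x_p)$ over the positions of the stage in $J$. The second is, for each $a\le i$ and each word $w$ of length at most $k$, the number of occurrences of $w$ inside the stage that start at multiples of $a$ in $J$.

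Each position contributes to these statistics a vector of $\ell^1$ norm $O(i^3)$ that depends on at most two consecutive blocks. So the conditional expectation of the statistics, given the even blocks, is a constant plus a sum of functions of single even blocks, each of norm $O(i^4)$. Fix the even blocks by Lemma~\ref{round}, and then fix the odd blocks in the same way. Every statistic is now within $O(i^4)$ of its original expectation. For an initial segment of the stage, the error is $O(i^5)$.

\medskip\noindent\emph{Verification.} Let $r=g^a$ with $b\nmid a$, and let $i\ge a$. A subinterval of $[0,1)$ consists of $O(k)$ $g$-adic intervals of length at least $g^{-k}$ and parts of two more of length $g^{-k}$. Also $\ell2^ig^{-k}=O(1)$. So each initial segment of stage $i$ contributes $O(i^6)$ to $ND_N(\xi,r)$. There are $O(\log N)$ stages to consider, which gives $D_N(\xi,r)=O((\log N)^7/N)$.

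On the other hand, \eqref{bias} gives
\[
\sum_{p<bN}\cos(2\pi p/b)\chi(x_p)\ge\frac{c_3N}{\sqrt{\log N}}-O((\log N)^6).
\]
The left side is $\sum_{n<N}F(\{s^n\xi\})$ for a fixed function $F$ of mean zero that depends only on the first digit in base $s$. Hence $D_N(\xi,s)\ge c(\log N)^{-1/2}$ for all large $N$.\qed

\end{document}
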